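\documentclass[12pt,twoside,leqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\C}{{\mathbb C}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\bB}{{\mathbb S}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\z}{\zeta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\title[Optimal growth in the corona problem]{The optimal growth of the solutions of the corona problem in the unit ball}
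\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast the solutions of the corona problem in the unit ball of $\C^n$, $n\ge3$, can be forced to grow. For data with $\delta\le|g|\le1$ the answer is a power of $\log\log\frac1{1-|z|}$, and the best exponent is comparable to $\log(1/\delta)$ as $\delta\to0$. We deduce lower bounds for the constants in the corona theorems for Hardy, weighted Hardy and Morrey spaces.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $\B$ is the open unit ball of $\C^n$ and $\sigma$ is the normalized measure on the sphere $\bB=\p\B$. Consider a holomorphic map $g=(g_1,\ldots,g_m)$ such that
\begin{equation}\label{eqn:corona}
0<\delta\le|g(z)|\le1,\qquad z\in\B .
\end{equation}
The corona problem asks for holomorphic solutions, as small as possible, of
\begin{equation}\label{eqn:bezout}
g\cdot f=g_1f_1+\cdots+g_mf_m=1 .
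\end{equation}
For $n=1$, Carleson \cite{Ca} found bounded solutions. For $n>1$, solutions have been found in spaces slightly larger than $H^\infty$: in $H^p$ for $p<\infty$ \cite{Am,An}, and in $BMOA$ \cite{Va1,An-Car,Cos-Saw-Wick}. Cascante, F\`abrega and Ortega \cite{Ca-Fa-Or} showed that $f\mapsto g\cdot f$ has a linear right inverse $\T_g$ which is bounded on the Morrey spaces and on every $H^p(\theta)$ with $1<p<\infty$ and $\theta\in\A_p$. The best pointwise estimate that these results give is $|f(z)|\lesssim\log\frac{e}{1-|z|}$. In the negative direction there are Cole's example on a Riemann surface (see \cite{Ga}) and examples on weakly pseudoconvex domains \cite{Si,Fo-Si}; see also \cite{Xi} for the $H^p$ problem on such domains.

The purpose of this paper is to find how close to $H^\infty$ one can really get. Put
$$\omega(r)=\log\log\frac{e^e}{1-r},\qquad C_g(r)=\inf_f\ \sup_{|z|<r}|f(z)|,$$
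where $f$ runs over the holomorphic solutions of \eqref{eqn:bezout} on $r\B$.

\begin{thm}\label{thm:main}
There is an absolute constant $K$ such that the following assertions hold for $0<\delta\le1/8$.
\begin{enumerate}
\item If $n\ge3$, there is a pair $g=(g_1,g_2)$ satisfying \eqref{eqn:corona} such that, for all $r$ close enough to $1$,
$$C_g(r)\ge\omega(r)^{\log_2(1/\delta)-K}.$$
\item For all $n,m$ and every $g$ satisfying \eqref{eqn:corona}, equation \eqref{eqn:bezout} has a holomorphic solution on $\B$ with
$$|f(z)|\le C(n,m,\delta)\,\omega(|z|)^{K\log_2(1/\delta)} .$$
\end{enumerate}
\end{thm}

Thus, for $n\ge3$, the powers of $\log\log\frac1{1-|z|}$ form the exact scale of the problem. Assertion (i), which is the main result, says much more than the absence of bounded solutions. It excludes every further iterate of the logarithm, and it shows that no single power of $\omega$ serves for all data. The corona constant $\delta$ governs the \emph{order} of growth, whereas in the disc it only governs the size of a bound. Our proof of (i) needs $n\ge3$, and we do not determine the optimal growth for $n=2$.

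We also obtain lower bounds in the spaces of \cite{Ca-Fa-Or}, whose norms are recalled in Section \ref{sect:prelim}.

\begin{cor}\label{cor:weights}
Let $n\ge3$ and $\kappa>0$. There is a pair $g$ satisfying \eqref{eqn:corona}, with $\delta\approx2^{-\kappa}$, which has the following properties for each $1<p<\infty$.
\begin{enumerate}
\item For all large $q$ and all small $s>0$, every solution of \eqref{eqn:bezout} satisfies $\|f\|_{H^q}\ge(\log q)^\kappa$ and $\|f\|_{HM^{p,s}}\ge(\log\frac1s)^\kappa$.
\item For all large $A$ there is a weight $\theta$, with $\int\theta\,d\sigma=1$ and $\A_1(\theta)\le A$, such that every solution satisfies $\|f\|_{H^p(\theta)}\ge(\log A)^\kappa$.
\item There is an integrable weight $\theta\ge1$ such that \eqref{eqn:bezout} has no solution in $H^p(\theta)\times H^p(\theta)$.
\end{enumerate}
\end{cor}

Let us outline the proofs, and indicate where the tools come from.

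In Section \ref{sect:data} we construct a bounded map $h$ from the ball of $\C^3$ to $\C^2$ whose zero set is a curve which does not degenerate at any scale. We take $g=(2\delta+h_1,h_2)$. The map $h$ is a sum of truncated terms of increasing frequency, as in the constructions of inner functions \cite{Al,Lo}. The use of uniformly transversal sections of a positive line bundle is in the spirit of \cite{Do}.

In Section \ref{sect:lower} we prove a quantitative Liouville theorem for the infinitesimal neighborhoods of this curve. Within a hyperbolic distance of about $\exp(2^k)$, any bounded function must somewhere agree to order $k$, up to a small error, with a polynomial in $h$. The place is found by nearly maximizing a weighted sum of Taylor coefficients, as in Ekeland's principle \cite{Ek}. An argument of Hartogs type then shows that the norm of a solution is at least $(c/\delta)^k$.

In Section \ref{sect:upper} we prove that passing from hyperbolic radius $L^{6/7}$ to radius $L$ costs only a fixed power of $1/\delta$. The model is Varopoulos' corona theorem for holomorphic martingales \cite{Va2}, and we use the Koszul complex and the exponential weights of Jones \cite{Jo}. Section \ref{sect:end} completes the proofs.

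An affirmative solution of the corona problem in several variables has been announced in \cite{Pa}. Insofar as it is meant to include $H^\infty(\B)$ for $n\ge3$, it is incompatible with Theorem \ref{thm:main}.

\section{Preliminaries}\label{sect:prelim}

\subsection{Notations}
We write $a\cdot b=\sum a_jb_j$, $\langle a,b\rangle=a\cdot\bar b$ and $|a|_\infty=\max|a_j|$. The ball algebra is $A(\B)$, and $f_r(z)=f(rz)$. With $I_{\z,\e}=\{\xi\in\bB:|1-\langle\xi,\z\rangle|<\e\}$, the weighted Hardy norm and, for $f\in H^p$, the Morrey norm are given by
$$\|f\|^p_{H^p(\theta)}=\sup_r\int_\bB|f_r|^p\theta\,d\sigma,\qquad
\|f\|^p_{HM^{p,s}}=\sup_{\z,\e}\e^{sp-n}\int_{I_{\z,\e}}|f|^pd\sigma .$$
We put $\A_1(\theta)=\|M_{HL}\theta/\theta\|_\infty$, where $M_{HL}$ is the maximal operator for the sets $I_{\z,\e}$. The hyperbolic distance is normalized so that the ball of center $0$ and radius $L$ is $(\tanh L)\B$.

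\subsection{The Siegel domain}
For $z=(z_0,z')$ and $w=(w_0,w')$ in $\C\times\C^2$, let
$$\tau(z)=\re z_0-|z'|^2,\qquad\rho(z,w)=z_0+\bar w_0-2\langle z',w'\rangle .$$
The domain $\U=\{\tau>0\}$ is biholomorphic to the ball of $\C^3$, and we let $O=(1,0)$ correspond to the origin. The translations
$$z\mapsto(z_0+2\langle z',a\rangle+|a|^2+is,\ z'+a),\qquad a\in\C^2,\ s\in\mathbb R,$$
preserve $\tau$ and $\rho$. With the dilations $D_\lambda z=(\lambda^2z_0,\lambda z')$ they generate a transitive group $\G$ of automorphisms. The \emph{ratio} of an element of $\G$ is its dilation factor $\lambda$.

On $\p\U$ we have the Kor\'anyi metric $|\rho|^{1/2}$ and the invariant measure $d\xi$. With $z^*=(z_0-\tau(z),z')\in\p\U$, we extend the metric to $\overline\U$ by
$$d(z,w)=|\rho(z^*,w^*)|^{1/2}+|\tau(z)-\tau(w)|^{1/2}.$$
It is translation invariant, and $D_\lambda$ multiplies it by $\lambda$. For $\xi\in\p\U$ we have $\re\rho(z,\xi)=\tau(z)+|z'-\xi'|^2$ and $\tau(z)^{1/2}\le d(z,\xi)\le2|\rho(z,\xi)|^{1/2}$.

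\begin{lem}\label{lem:descent}
Let $Y$ be a closed analytic subset of $\U$ without isolated points. If $z\in Y$ and $0<t<\tau(z)$, there is $w\in Y$ with $\tau(w)=t$ and $d(w,z)\le3\tau(z)^{1/2}$.
\end{lem}

\begin{proof}
The function $|1/\rho(\cdot,z^*)|$ attains its maximum over $Y\cap\{\tau\ge t\}$ on a compact set. If this set did not meet $\{\tau=t\}$, it would be open in $Y$ by the maximum principle. It would then be a compact analytic set, hence finite, which is impossible. So there is $w\in Y$ with $\tau(w)=t$ and $|\rho(w,z^*)|\le\rho(z,z^*)=\tau(z)$. The triangle inequality through $z^*$ gives the result.
\end{proof}

Fix $\beta\in C_c^\infty(0,\infty)$ equal to $1$ on $[1,2]$. For bounded $u$ on $\p\U$ define
$$\K u(z)=\int_{\p\U}k(\rho(z,\xi))u(\xi)\,d\xi,\qquad k(\rho)=c\int_0^\infty\beta(\lambda)\lambda^2e^{-\lambda\rho}d\lambda .$$

\begin{lem}\label{lem:kernel}
For a suitable $c$, the operator $\K$ reproduces the functions $e^{-\lambda z_0}\vartheta(z')$, with $\lambda\in\{1,2\}$ and $\vartheta$ entire, which are bounded on $\U$. Moreover, $\K u$ is holomorphic, and for $z,w\in\overline\U$,
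$$\int_{\p\U}|k(\rho(z,\xi))|\,(1+d(z,\xi))\,d\xi\lesssim1,\qquad|\K u(z)-\K u(w)|\lesssim\|u\|_\infty d(z,w).$$
\end{lem}

\begin{proof}
Integration by parts shows that $k$ and $k'$ decrease faster than any power of $|\rho|$ on $\re\rho\ge0$. This gives the integral estimate. It also bounds the Euclidean gradient of $\K u$ on the convex set $\overline\U\cap\{|z'|\le1\}$. In the last estimate we may assume that $d(z,w)\le1$ and $z'=0$, and then $|z-w|\lesssim d(z,w)$. For the first assertion, Fourier inversion in $\operatorname{Im}\xi_0$ leaves the reproducing formula of the Fock space,
$$\vartheta(z')=(2\lambda/\pi)^2\int_{\C^2}e^{2\lambda\langle z',\xi'\rangle-2\lambda|\xi'|^2}\vartheta(\xi')\,d\xi'.$$
\end{proof}

\subsection{Theta functions}
Take an abelian surface and a very ample line bundle on it. By the Appell--Humbert theorem \cite{Mu}, in suitable linear coordinates its sections are the entire functions on $\C^2$ such that
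$$\vartheta(z'+a)=\alpha(a)e^{2\langle z',a\rangle+|a|^2}\vartheta(z')$$
for all $a$ in a lattice, where $|\alpha(a)|=1$. By Bertini's theorem there are sections $\vartheta_1,\vartheta_2$ whose divisors meet transversally, in a nonempty set, and a section $\vartheta_0$ without zeros on that set. Put
$$Z=(Z_0,Z_1,Z_2),\qquad Z_j(z)=e^{-z_0}\vartheta_j(z').$$
The map $Z$ is invariant under a cocompact group $\G_0$ of translations and is bounded on $\overline\U$. We normalize it so that $|Z_j|\le1/4$ there.

The Jacobian of $Z$ does not vanish on $\Sigma=\{\tau=1,\ Z_1=Z_2=0\}$, and $\Sigma$ is compact modulo $\G_0$. Hence there is an \emph{absolute} constant $c_0\in(0,1/4)$ such that, for every $x\in\Sigma$, the inverse branch $\Phi_x$ of $Z$ through $x$ is defined on
$$\Pi(v_0)=\{(v,u)\in\C\times\C^2:\ |v-v_0|<4c_0,\ |u|_\infty<4c_0\},\qquad v_0=Z_0(x),$$
and takes its values in $\{d(\cdot,x)<1/2\}$.

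\subsection{An integral formula}
We need a form of Weil's formula. Let $\Omega\subset\C^3$ be a Euclidean ball, and let $\Psi=(h,\ell)$, with values in $\C^2\times\C$, be holomorphic near $\overline\Omega$. Assume that $\Psi(\p\Omega)$ does not meet the polydisc $\Delta=\{|t|_\infty<\e_0\}\times\{|\z|<4\}$. Then $\Psi$ is a finite proper map from $\Omega\cap\Psi^{-1}(\Delta)$ to $\Delta$. Let $J=\det\Psi'$ and $H(z,w)=\det\int_0^1\Psi'(z+s(w-z))\,ds$. For $z\in\Omega$ with $|\ell(z)|<r<4$, put
$$\mathcal B_rF(z,t)=\frac1{2\pi i}\int_{|\z|=r}\ \sum_{w\in\Omega,\ \Psi(w)=(t,\z)}F(w)\frac{H(z,w)}{J(w)}\ \frac{d\z}{\z-\ell(z)} .$$

\begin{lem}\label{lem:weil}
If $F$ is holomorphic on $\Omega$, then $F(z)=\mathcal B_rF(z,h(z))$ whenever $|h(z)|_\infty<\e_0$ and $|\ell(z)|<r$. When $h(z)=0$, it suffices that $F$ be holomorphic near $\Omega\cap\{h=0,\ |\ell|\le r\}$.
\end{lem}

\begin{proof}
The sum is holomorphic in $(t,\z)$ off the critical values. It is locally square integrable, by a change of variables, so it extends holomorphically to $\Delta$. We have $H(z,z)=J(z)$. If $\Psi(w)=\Psi(z)$ and $w\ne z$, then $H(z,w)=0$, because the matrix annihilates $w-z$. Cauchy's formula now gives the identity when $\Psi(z)$ is a regular value, and continuity gives it in general. For the last assertion, shrink $\Delta$.
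\end{proof}

\section{Construction of the corona data}\label{sect:data}

Fix $0<\delta\le1/8$. Our local model is
$$A_v(u)=(vu_2+\delta u_1,\ u_2),\qquad W=A_{Z_0}(Z_1,Z_2)=(Z_0Z_2+\delta Z_1,\ Z_2).$$
Let $F:\U\to\C^2$ be holomorphic. A \emph{chart for $F$ with error $\e$} is a biholomorphic map $\Phi$, from a polydisc $\Pi(v_0)\subset\{|v|\le1/4\}$ onto a relatively compact subset of $\U$, such that $|F(\Phi(v,u))-A_v(u)|\le\e$.

\begin{lem}\label{lem:chart}
The following assertions hold if $\e>0$ is small enough in terms of $\delta$.
\begin{enumerate}
\item Let $\Phi$ be a chart for $F$ with error $2\e$. If $|v-v_0|<4c_0$ and $|A_v^{-1}t|_\infty<2c_0$, there is a unique point $\psi_v(t)=\Phi(v,u)$ with $|u|_\infty\le3c_0$ and $F(\psi_v(t))=t$. It depends holomorphically on $(v,t)$ and continuously on $F$.
\item If $\tau(w)=1$ and $|W(w)|\le\e$, then $w=\Phi_x(v,u)$ for some $x\in\Sigma$, with $|u|_\infty\le3c_0$.
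\end{enumerate}
\end{lem}

\begin{proof}
Since $\|A_v^{-1}\|\lesssim1/\delta$, Cauchy's estimates show that
$$u\mapsto A_v^{-1}t-A_v^{-1}\big(F(\Phi(v,u))-A_v(u)\big)$$
is a contraction of $\{|u|_\infty\le3c_0\}$ when $\e/(c_0\delta)$ is small. This proves (i). Assertion (ii) holds because $\{\tau=1\}$ is compact modulo $\G_0$, and $\Sigma$ is the zero set of $W$ in it.
\end{proof}

We fix such an $\e$, and we call $v\mapsto\psi_v(0)$ the \emph{central curve} of the chart. Note that $\psi_v$ is defined on the whole disc $\{(\z v,\z):|\z|<2c_0\}$, whose size does not depend on $\delta$.

\begin{prop}\label{prop:family}
There is a family $\F$ of holomorphic maps $\U\to\C^2$, compact for locally uniform convergence and invariant under composition with $\G$, with the following properties.
\begin{enumerate}
\item Some member of $\F$ has a zero.
\item Every $F\in\F$ satisfies $|F|\le3/4$ and $|F_1|\le|F_2|/4+\delta/2$.
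\item If $F\in\F$, every irreducible component $Y$ of $F^{-1}(0)$ contains the central curve of a chart for $F$ with error $\e$. In particular $Y$ is a curve, and $F'$ has rank $2$ on $Y$ outside a discrete set.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eta=\delta/30$. Let $\chi:[0,\infty)\to[0,1]$ be equal to $1$ on $[0,\eta/2]$, equal to $0$ on $[\eta,\infty)$, and linear in between. Let $q$ be large in terms of $\delta$ and $\e$. Put $W^j=W\circ D_{q^j}$ and $\K_ju=\K(u\circ D_{q^{-j}})\circ D_{q^j}$, and define
$$S_{-1}=0,\qquad R_j=\K_j\big(\chi(|S_{j-1}|)W^j\big),\qquad S_j=S_{j-1}+R_j,\qquad j\ge0 .$$
Let $E_j=\{\xi\in\p\U:|S_{j-1}(\xi)|\le\eta\}$. By Lemma \ref{lem:kernel}, $\K_jW^j=W^j$, and there is an absolute constant $C$ such that on $\overline\U$
\begin{gather}
|S_j(z)-S_j(w)|\le Cq^jd(z,w),\label{eqn:lip}\\
|R_j(z)-\chi(|S_{j-1}(z)|)W^j(z)|\le C/(\eta q),\label{eqn:model}\\
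|R_j(z)|\le Cq^{-j}/d(z,E_j)\le Cq^{-j}\tau(z)^{-1/2}.\label{eqn:tail}
\end{gather}
Here \eqref{eqn:model} uses \eqref{eqn:lip} for $S_{j-1}$. By \eqref{eqn:tail}, the maps $S_j$ converge on $\U$ to a holomorphic map $S$.

\emph{The range of $S$.} We claim that
\begin{equation}\label{eqn:freeze}
|S_j(z)|\ge4\eta\quad\Longrightarrow\quad|S(z)-S_j(z)|\le\eta .
\end{equation}
Let $r=\eta q^{-j}/C$, and let $B_i$ be the $d$-ball in $\overline\U$ of center $z$ and radius $2^{-i}r$. By \eqref{eqn:lip}, $|S_j|\ge3\eta$ on $B_0$. We show by induction that $|R_{j+i}|\le2^{-i}\eta$ on $B_i$ for $i\ge1$. The previous steps give $|S_{j+i-1}|\ge2\eta$ on $B_{i-1}$, so $d(B_i,E_{j+i})\ge2^{-i}r$. By \eqref{eqn:tail}, $|R_{j+i}|\le C^2(2/q)^i/\eta\le2^{-i}\eta$ on $B_i$. This proves \eqref{eqn:freeze}.

Given $z$, apply \eqref{eqn:freeze} and \eqref{eqn:model} to the first $j$ with $|S_j(z)|\ge4\eta$. We find that $S(z)$ is within $6\eta$ of $aW^j(z)$ for some $a\in[0,1]$. If there is no such $j$, this holds with $a=0$. Since $|W|\le1/2$ and $|W_1|\le(|W_2|+\delta)/4$, the map $S$ satisfies the inequalities in (ii).

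\emph{The map $S$ near its zeros.} Let $\N$ be the class of holomorphic maps $F:\U\to\C^2$ with this property: if $\tau(z)=q$ and $|F(z)|<q^{-1/2}$, then
$$|F-W|\le\e\quad\text{on}\quad X(z)=\{w:\ d(w,z)\le4q^{1/2},\ \tau(w)\ge1/2\}.$$
This class is closed under locally uniform limits and under composition with $\G_0$.

We claim that $S\circ D_{q^{-j}}\in\N$ for all $j\ge0$. Let $z$ be as in the definition. By \eqref{eqn:tail}, $|S_{j-1}(D_{q^{-j}}z)|\lesssim q^{-1/2}$. By \eqref{eqn:lip}, $|S_{j-1}|\lesssim q^{-1/2}$ on all of $D_{q^{-j}}X(z)$. On that set $\chi(|S_{j-1}|)=1$, so $|R_j-W^j|\lesssim1/(\eta q)$ by \eqref{eqn:model}. Finally, $|S-S_j|\lesssim1/q$ there by \eqref{eqn:tail}. This proves the claim.

\emph{The family $\F$.} Let $\F$ consist of the maps $F$ which satisfy the inequalities in (ii) and such that, for each $\lambda>0$, there is $\gamma\in\G$ of ratio in $[\lambda,q\lambda]$ with $F\circ\gamma\in\N$. This family is $\G$-invariant. After composing $\gamma$ with an element of $\G_0$, we can take it in a compact subset of $\G$ which depends only on $\lambda$. Hence $\F$ is compact.

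Since $R_0=W$, we have $|S-W|\le\e$ on $\{\tau\ge1/2\}$, and $S$ has a zero by Lemma \ref{lem:chart}. The zero set of a map from $\C^3$ to $\C^2$ has no isolated points. So Lemma \ref{lem:descent} gives $\gamma_\nu\in\G$, with ratios tending to $0$, such that $S(\gamma_\nu O)=0$. By the last claim and the same compactness argument, any limit of the maps $S\circ\gamma_\nu$ belongs to $\F$. This proves (i).

Let $F$ and $Y$ be as in (iii). Composing with some $\gamma$ of small ratio, we may assume that $F\in\N$ and that $Y$ meets $\{\tau>q\}$. Two applications of Lemma \ref{lem:descent} give $z,w\in Y$ with $\tau(z)=q$, $\tau(w)=1$ and $d(z,w)\le3q^{1/2}$. Then $|W(w)|\le\e$, so $w=\Phi_x(v,u)$ as in Lemma \ref{lem:chart}(ii). The image of $\Phi_x$ lies in $X(z)$, so $\Phi_x$ is a chart for $F$ with error $\e$. By Lemma \ref{lem:chart}(i), $w$ lies on its central curve, and $F'(w)$ has rank $2$. Therefore $Y$ contains this curve.
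\end{proof}

We now fix $h\in\F$ such that $h(O)=0$ and $h'(O)$ has rank $2$, and we put
\begin{equation}\label{eqn:data}
g=(2\delta+h_1,\ h_2).
\end{equation}
Then $|g|\le1$. If $|h_2|\le\delta$, then $|g_1|\ge2\delta-3\delta/4$. So $g$ satisfies \eqref{eqn:corona}.

\section{The lower estimate for 2 generators}\label{sect:lower}

\begin{thm}\label{thm:lower}
Let $g$ be given by \eqref{eqn:data}, let $b>2$, and let $L_k=\exp(3k^3b^k)$. For all large $k$, every holomorphic solution of $g\cdot f=1$ on the hyperbolic ball of center $O$ and radius $L_k$ satisfies
$$\sup|f_1|\ge\Big(\frac{c_0^2}{2\delta}\Big)^k .$$
\end{thm}

Assume, to the contrary, that for infinitely many $k$ there is a solution with $M_k=\sup|f_1|<(c_0^2/2\delta)^k$. We put $f^k=f_1/M_k$. In this section $k$ tends to infinity through such values, and distances are hyperbolic.

\subsection{An almost extremal section}
A \emph{$k$-section} of $h$ is a holomorphic map $\psi:\{|t|_\infty<1/k\}\to\U$ with $h(\psi(t))=t$. Its \emph{center} is $\psi(0)$. By the Schwarz lemma, $\psi(t)$ is within $\operatorname{artanh}(k|t|_\infty)$ of the center. We expand
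$$f^k(\psi(t))=\sum_{j\ge0}a_j(\psi)(t)$$
in homogeneous polynomials. These are given the scalar product and the norm $\|\cdot\|$ of $L^2$ of the torus. If the center is within $L_k-1$ of $O$, then $\|a_j(\psi)\|\le(2k)^j$. Define
$$\Lambda_j=\exp(k^3b^{k-j}),\qquad\E(\psi)=\sum_{j=0}^k\Lambda_j\|a_j(\psi)\|^2 .$$
Thus $\Lambda_{j-1}=\Lambda_j^b$, $L_k=\Lambda_0^3$, and $0\le\E\le\Lambda_0^2$ on these sections when $k$ is large.

Start with a $k$-section centered at $O$. Whenever some $k$-section, centered within $k$ of the current center, increases $\E$ by more than $1$, move to it. This happens at most $\Lambda_0^2$ times, so all the centers examined are within $k(\Lambda_0^2+1)<L_k-1$ of $O$. Let $\psi^*$ be the last section.

We move the center of $\psi^*$ to $O$ by an element of $\G$. This replaces $h$ by a map $h^k\in\F$. We keep the notations $f^k$ and $\psi^*$, and from now on ``section'' means $k$-section of $h^k$. Passing to a subsequence, $h^k\to h^\infty\in\F$. The curve $V=\{h^\infty=0\}$ contains $O$. Put $y_j=a_j(\psi^*)$ and
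$$D(\psi)=\sum_{j=0}^k\Lambda_j\|a_j(\psi)-y_j\|^2,\qquad u(\psi)=2\sum_{j=0}^k\Lambda_j\langle y_j-a_j(\psi),y_j\rangle .$$
Then $u(\psi^*)=0$ and $\E(\psi)-\E(\psi^*)=D(\psi)-\re u(\psi)$. Hence
\begin{equation}\label{eqn:extremal}
D(\psi)\le1+\re u(\psi)
\end{equation}
for all sections centered within $k$ of $O$.

\subsection{Propagation along the curve}
The next lemma is the key step. Its proof shows that $u(\psi)$ is almost a holomorphic function of the center of $\psi$, and then applies Harnack's inequality.

\begin{lem}\label{lem:propagate}
Every $x\in V$ has a neighborhood $N$ with the following property. If for each large $k$ there is a section $\psi^k$ centered in $N$, and $\re u(\psi^k)=O(1)$, then $\re u(\psi)=O(1)$ uniformly over all sections centered in $N$.
\end{lem}

\begin{proof}
Constants may depend on $x$, $h^\infty$ and $b$, but not on $k$. The letter $\Gamma$ stands for quantities bounded by $e^{O(k\log k)}$.

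\emph{Step 1: local coordinates.} Choose an affine function $\ell$ which vanishes at $x$ and is not constant on any branch of $V$ at $x$. Let $J^k$ be the Jacobian of $\Psi^k=(h^k,\ell)$. By Proposition \ref{prop:family}(iii), $J^\infty$ does not vanish identically on any branch. So there is a small ball $\Omega$ centered at $x$ such that neither $\ell$ nor $J^\infty$ vanishes on $V\cap\overline\Omega\setminus\{x\}$. Multiplying $\ell$ by a constant, we may assume that $|\ell|>5$ on $V\cap\p\Omega$.

For some $\e_0>0$ and all large $k$, Lemma \ref{lem:weil} applies to $\Psi^k$, the number of sheets is independent of $k$, and
$$|J^k|\gtrsim1\quad\text{on}\quad\Omega\cap\{|h^k|_\infty<\e_0,\ 1/2<|\ell|<4\}.$$
For $1/2<|\z|<4$, the preimages of $(t,\z)$ are therefore given by sections $\psi_{\z,i}(t)$. These are defined for $|t|_\infty<\e_0$ and are locally holomorphic in $\z$. We put
$$V^k(r)=\Omega\cap\{h^k=0,\ |\ell|\le r\},\qquad N=\Omega\cap\{|\ell|<1\}.$$
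Fix $\alpha\in(2/b,1)$, and radii $1<r_1<r_2<r_3=3^{1-\alpha}$.

\emph{Step 2: Harnack's inequality.} There is $C$ such that, for large $k$, every function $G$ holomorphic near $V^k(r_1)$ with $\re G>0$ on $V^k(r_1)$ satisfies
\begin{equation}\label{eqn:harnack}
\max_{V^k(1)}\re G\le C\min_{V^k(1)}\re G .
\end{equation}
Otherwise, Cayley transforms give, along a subsequence, functions $\phi_k$ with $|\phi_k|<1$ on $V^k(r_1)$, and points $z_k,w_k\in V^k(1)$ with $\phi_k(z_k)=0$ and $|\phi_k(w_k)|\to1$. The functions $\mathcal B_{r_1}\phi_k(\cdot,0)$ are holomorphic and locally uniformly bounded on $\Omega'=\Omega\cap\{|\ell|<r_1\}$. They agree with $\phi_k$ where $h^k=0$. Let $\phi$ be a limit of them.

The points of $V$ at which $h^\infty$ has rank $2$ are limits of zeros of $h^k$, so $|\phi|\le1$ on $V\cap\Omega'$. This curve is connected: $\ell$ maps each of its components properly onto a disc, so each of them contains $x$. But $|\phi|$ takes both values $0$ and $1$ on it, which contradicts the maximum principle.

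\emph{Step 3: a holomorphic approximation of $u$.} Let
$$\D=\max_{|\z|=1,\,i}D(\psi_{\z,i}),\qquad m_j(r)=\max_{|\z|=r,\,i}\|a_j(\psi_{\z,i})-y_j\| .$$
For $j\le k$ we have $m_j(1)\le(\D/\Lambda_j)^{1/2}$ and $m_j(3)\le\Gamma$. The function $\z\mapsto\max_i\log\|a_j(\psi_{\z,i})-y_j\|$ is subharmonic, so the three circles theorem gives
$$m_j(r_3)\le\Gamma(\D/\Lambda_j)^{\alpha/2}.$$

Let $F=f^k-\sum_{j\le k}y_j\circ h^k$, and expand $\mathcal B_{r_3}F(z,t)=\sum_jB_j(z)(t)$ in homogeneous polynomials in $t$. For $j\le k$, the part of degree $j$ of $F\circ\psi_{\z,i}$ is $a_j(\psi_{\z,i})-y_j$. The other factors in the integral are holomorphic and uniformly bounded for $|t|_\infty<\e_0$, provided that $|\ell(z)|<r_2$. Hence, on $\Omega\cap\{|\ell|<r_2\}$,
\begin{equation}\label{eqn:Bj}
\|B_j(z)\|\le\Gamma\max_{l\le j}m_l(r_3)\le\Gamma(\D/\Lambda_j)^{\alpha/2},\qquad j\le k .
\end{equation}

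Let $\psi$ be any section centered in $V^k(r_1)$. For $|t|_\infty\le k^{-2}$, the point $\psi(t)$ stays in $\Omega\cap\{|\ell|<r_2\}$, and Lemma \ref{lem:weil} gives
$$F(\psi(t))=\sum_lB_l(\psi(t))(t).$$
Compare the terms of degree $j$. The right side contributes $B_j(\psi(0))$ and Taylor coefficients of the maps $B_l\circ\psi$ with $l<j$. So $a_0(\psi)-y_0=B_0(\psi(0))$, and by \eqref{eqn:Bj} and Cauchy's estimates,
$$\|a_j(\psi)-y_j-B_j(\psi(0))\|\le\Gamma(\D/\Lambda_{j-1})^{\alpha/2},\qquad1\le j\le k .$$
Consequently, the holomorphic function $\tilde u(z)=-2\sum_{j\le k}\Lambda_j\langle B_j(z),y_j\rangle$ satisfies
\begin{equation}\label{eqn:approx}
|u(\psi)-\tilde u(\psi(0))|\le\Gamma\,\D^{\alpha/2}\sum_{j=1}^k\Lambda_j^{1-\alpha b/2}\le\D^{\alpha/2}
\end{equation}
for large $k$, because $\alpha b>2$ and $\Lambda_j\ge\exp(k^3)$.

\emph{Step 4: conclusion.} Every point of $V^k(r_1)$ with $|\ell|=r_1$ is the center of a section. By \eqref{eqn:extremal} and \eqref{eqn:approx}, the function $G=\tilde u+2+\D^{\alpha/2}$ has positive real part at these points, and hence on all of $V^k(r_1)$. By hypothesis, $\re G(\psi^k(0))\lesssim1+\D^{\alpha/2}$. Now \eqref{eqn:harnack} and \eqref{eqn:approx} give
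$$\re u(\psi)\lesssim1+\D^{\alpha/2}$$
for every section centered in $V^k(1)$. Applying this and \eqref{eqn:extremal} to the sections $\psi_{\z,i}$ with $|\z|=1$, we get $\D\lesssim1+\D^{\alpha/2}$. So $\D=O(1)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
By Proposition \ref{prop:family}(iii), an irreducible component of $V$ through $O$ contains the central curve of a chart $\Phi$ for $h^\infty$ with error $\e$. Take a compact connected subset of $V$ which contains $O$ and the part $|v-v_0|\le c_0$ of this curve. Cover it by finitely many neighborhoods of its points given by Lemma \ref{lem:propagate}.

If two of these neighborhoods meet on $V$, their intersection contains a zero of $h^\infty$ of rank $2$. It then contains the center of a section for each large $k$. Starting from $u(\psi^*)=0$, finitely many applications of the lemma, together with \eqref{eqn:extremal}, show that $D(\psi)=O(1)$ for all sections centered in any of the neighborhoods.

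For large $k$, $\Phi$ is a chart for $h^k$ with error $2\e$. Let $\psi_v$ be the corresponding sections from Lemma \ref{lem:chart}. We have shown that
$$\|a_k(\psi_v)-y_k\|^2\lesssim\exp(-k^3),\qquad|v-v_0|\le c_0 .$$
The function $\z\mapsto f^k(\psi_v(\z v,\z))$ is bounded by $1$ for $|\z|<2c_0$, so $|a_k(\psi_v)(v,1)|\le(2c_0)^{-k}$. Hence $|y_k(v,1)|\le c_0^{-k}$ for $|v-v_0|\le c_0$. The coefficient of $v^k$ in this polynomial is $y_k(1,0)$, and so
$$|y_k(1,0)|\le c_0^{-2k}.$$
On the other hand, at the point $\psi^*(t_1,0)$ the equation $g\cdot f=1$ reads $(2\delta+t_1)M_kf^k=1$. Therefore $|y_k(1,0)|=M_k^{-1}(2\delta)^{-k-1}>c_0^{-2k}$, a contradiction.
\end{proof}

\section{The upper estimate for $m$ generators}\label{sect:upper}

Let $r_L=1-e^{-L}$, and let $M(L)$ be the supremum of $C_g(r_L)$ over all $g$ satisfying \eqref{eqn:corona}. In this section $K$ denotes absolute constants, while $C$ may depend on $n,m,\delta$. By \cite{Cos-Saw-Wick}, equation \eqref{eqn:bezout} has a solution whose $BMOA$ norm is at most $C$. Hence
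\begin{equation}\label{eqn:apriori}
M(L)\le CL,\qquad L\ge1 .
\end{equation}

\begin{prop}\label{prop:recursion}
If $L\ge L_0(n,m,\delta)$, then
$$M(L)\le K\delta^{-5}\big(M(L^{6/7})+\log L\big).$$
\end{prop}

We replace $g$ by its dilate $g_{r_L}$ and look for a solution in $A(\B)^m$. A quantity is called \emph{moderate} if it is $O(L^a)$ for some $a$, and \emph{negligible} if it is $O(L^{-a})$ for every $a$, uniformly in $g$ and in all indices. Functions on $\bB$ are measured in the supremum norm, and the following definitions apply to vectors componentwise.

\subsection{Functions which are holomorphic at small scales}
Put $l=\lceil\log^2L\rceil$ and $N_i=2^{il}$. Let $\HH_i$ be the ideal of functions in $A(\B)$ vanishing at $0$ to order at least $N_i$. We write $\phi\equiv_i\psi$ if the distance from $\phi-\psi$ to $\HH_i$ is negligible.

Let $\LL_i$ be the class of $\phi\in C(\bB)$ for which there are a moderate $\Lambda$ and functions $\phi_\xi\in A(\B)$, $\xi\in\bB$, such that
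$$\|\phi_\xi\|_\infty\le\Lambda,\qquad|\phi(\z)-\phi_\xi(\z)|\le\Lambda\big(N_i|1-\langle\z,\xi\rangle|\big)^{1/2}.$$
These classes increase with $i$, and they are stable under a bounded number of sums and products. The class $\LL_i$ contains the moderate elements of $A(\B)$. It also contains Lipschitz functions of moderate polynomials of degree at most $2N_i$: take $\phi_\xi=\phi(\xi)$ and apply the Schwarz lemma on $(1+1/N_i)\B$.

Let $T_d$ multiply the homogeneous part of degree $k$ by $\beta_0(k/d)$, where $\beta_0$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On $A(\B)$ we have $\|T_d\|\le K$, and $T_d$ tends strongly to the identity.

\begin{lem}\label{lem:product}
If $\phi\in\LL_i$, and $F$ is moderate with $F\equiv_{i+1}0$, then $\phi F\equiv_i0$.
\end{lem}

\begin{proof}
We may assume that $F\in\HH_{i+1}$. Let $P_d$ be the Cauchy projection followed by $T_{2d}-T_d$. Summation by parts bounds its kernel by $Cd^n(1+d|1-\langle\xi,\z\rangle|)^{-n-1}$. Hence
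$$|P_d(\phi F)(\xi)-P_d(\phi_\xi F)(\xi)|\le C\Lambda\|F\|_\infty(N_i/d)^{1/2}.$$
Sum over $d=2^{j-1}N_{i+1}$, $j\ge0$. The total error is negligible. The partial sums of $\sum P_d(\phi F)$ belong to $\HH_i$, and $\sum P_d(\phi_\xi F)(\xi)$ converges boundedly to $(\phi F)(\xi)$. So the integral of $\phi F$ against any measure of norm one which annihilates $\HH_i$ is negligible. The Hahn--Banach theorem concludes the proof.
\end{proof}

Define
$$G(x)=\frac{\bar x}{\max(|x|^2,\delta^2/4)},\qquad\gamma(x)=1-x\cdot G(x),\qquad x\in\C^m .$$
Then $|G|\le2/\delta$, and $G$ is $K\delta^{-2}$-Lipschitz. The function $\gamma$ is nonnegative and vanishes for $|x|\ge\delta/2$.

\begin{lem}\label{lem:local}
Let $0\le i<i'$, and assume that $R=(i'-i+3)l$ is moderate.
\begin{enumerate}
\item There is $s\in\LL_i$ with $|s|\le M(R)$ and $g\cdot s\equiv_{i'}1$. If $i=0$, we can take $s\in A(\B)^m$.
\item If $i\ge1$ and $x$ is a polynomial map of degree at most $2N_{i-1}$ with $|x|\le K$, there is $t\in\LL_i$ with $|t|\le CR$ and $(g-x)\cdot t\equiv_{i'}\gamma(x)$.
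\end{enumerate}
\end{lem}

\begin{proof}
Cover $\bB$, with bounded overlap, by sets $I_{\xi_\nu,3/N_i}$; for $i=0$ use only one. Choose the cover so that it has a subordinate partition of unity $\chi_\nu$ which is $CN_i^{1/2}$-Lipschitz for the metric $|1-\langle\z,\xi\rangle|^{1/2}$. Let $\varphi_\nu$ be the involution of $\B$ which exchanges $0$ and $(1-1/N_i)\xi_\nu$. Take a solution $f_\nu$ for the data $g\circ\varphi_\nu$ on $r_R\B$, with $|f_\nu|\le M(R)$, and put
$$r=1-1/N_{i'+2},\qquad s_\nu(z)=f_\nu(r_R\varphi_\nu(rz)),\qquad s=\sum_\nu\chi_\nu s_\nu\in\LL_i .$$
On $\supp\chi_\nu$ we have $1-|\varphi_\nu(r\z)|\gtrsim N_i/N_{i'+2}$, by \cite[Theorem 2.2.2]{Ru}. There the Schwarz lemma gives
$$|g\circ\varphi_\nu(r_R\varphi_\nu(r\z))-g(r\z)|\lesssim e^{-R}N_{i'+2}/N_i\le2^{-l}.$$
So $g_r\cdot s-1$ is negligible. By Bernstein's inequality $T_{N_{i'+1}}(g-g_r)$ is negligible, whence $g\equiv_{i'+1}g_r$. Lemma \ref{lem:product} now gives (i).

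For (ii), note that $x-x(\xi_\nu)$ is negligible on $\supp\chi_\nu$. If $|x(\xi_\nu)|\le\delta/2$, then $\delta/2\le|g-x(\xi_\nu)|\le2$. Construct $s_\nu$ for these data, using \eqref{eqn:apriori} with $\delta/4$ in place of $\delta$, and take $t=\sum\chi_\nu\gamma(x(\xi_\nu))s_\nu$.
\end{proof}

\subsection{A square function estimate}
Put $w=\lceil L^{1/2}\rceil$ and $B=\lceil L^{1/3}\rceil$. Choose $J\in[2w,4w]$ such that $J/B$ is a power of $2$. For $j\ge1$ define
$$i_j=2wj,\qquad x_j=\frac1w\sum_{i=i_j-w}^{i_j-1}T_{N_i}g ,$$
and for $j\le0$ put $i_j=0$ and $x_j=g(0)$. For $j\ge1$, we have $|x_j|\le K$, the degree of $x_j$ is at most $2N_{i_j-1}$, and $g-x_{j+1}\in\HH_{i_j+w}$. Let
$$G_j=G(x_j)\in\LL_{i_j},\qquad\epsilon_j=1-x_{j+1}\cdot G_j .$$

\begin{lem}\label{lem:square}
Let $k\ge1$, and let $\mu$ be a probability measure on $\bB$ which annihilates $\HH_{i_k+1}$. If $k<j_1<j_2<\cdots\le J+1$, then
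$$\sum_\nu\int|x_{j_{\nu+1}}-x_{j_\nu}|^2d\mu\le K .$$
Moreover, $\sum_{j=k}^J\int|\epsilon_j|\,d\mu\le ClJ^{1/2}$.
\end{lem}

\begin{proof}
The first estimate follows from the computation behind the IMS localization formula for Schr\"odinger operators. Let $d_i=(T_{N_i}-T_{N_{i-1}})g$ for $i_k+w<i\le i_{J+1}$. By Lemma \ref{lem:product}, $\int\langle d_i,d_{i'}\rangle d\mu$ is negligible when $|i-i'|\ge2$.

We can write $x_{j_{\nu+1}}-x_{j_\nu}=\sum_ic_\nu(i)d_i$, where the vectors $c(i)=(c_\nu(i))_\nu$ satisfy $|c(i)|\le1$ and
$$\sum_i|c(i+1)-c(i)|^2\le2(J+1)/w\le K .$$
Append to $c(i)$ the coordinate $(2-|c(i)|^2)^{1/2}$. This at most doubles the last sum, and now $c(i)\cdot c(i')=2-\frac12|c(i)-c(i')|^2$. Therefore
$$\sum_\nu\int\Big|\sum_ic_\nu(i)d_i\Big|^2d\mu\le2\int\Big|\sum_id_i\Big|^2d\mu+K\sum_i|c(i+1)-c(i)|^2+1\le K .$$

For $j>k$, apply Lemma \ref{lem:local}(ii) with $x=x_j$, $i=i_j$ and $i'=i_j+2$. By Lemma \ref{lem:product}, $\gamma(x_j)\equiv_{i_j}(x_{j+1}-x_j)\cdot t$, with $|t|\le Cl$. Since $\gamma\ge0$ and $\epsilon_j=\gamma(x_j)-(x_{j+1}-x_j)\cdot G_j$, we get, up to a negligible error,
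$$\int|\epsilon_j|\,d\mu\le Cl\int|x_{j+1}-x_j|\,d\mu .$$
The second estimate follows from the first and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Proposition \ref{prop:recursion}}
Write $M=M(L^{6/7})\ge1$ and $e_j=1-g\cdot G_j$. Lemma \ref{lem:local}(i) provides $s_j\in\LL_{i_j}$, for $j>-B$, with $i'=i_{j+B}+2$ and $|s_j|\le M$. It also provides $s'_j\in\LL_{i_j}$, for $j\ge1$, with $i'=i_j+2$ and $|s'_j|\le Cl$. Put
$$F_j=(1+e_j)G_j+e_j^2s_j,\qquad F'_j=G_j+e_js'_j .$$
Then $F_j\in A(\B)^m$ for $j\le0$, and
$$1-g\cdot F_j=e_j^2(1-g\cdot s_j),\qquad1-g\cdot F'_j=e_j(1-g\cdot s'_j).$$
Thus, for $j\ge1$, each of $g\cdot F_{j-B}$, $g\cdot F_j$ and $g\cdot F'_j$ is $\equiv_{i_j+1}1$.

Let $\iota_g(a\wedge b)=(g\cdot a)b-(g\cdot b)a$ be the contraction of the Koszul complex. Let $u_j\in\LL_{i_j}$ be obtained from $F'_j\wedge(F_j-F_{j-B})$ by replacing $g$ with $x_{j+1}$ in $e_j$ and $e_{j-B}$. Lemma \ref{lem:product} gives
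$$F_j-F_{j-B}\equiv_{i_j}\iota_gu_j,\qquad1\le j\le J .$$
Since $g$ is bounded on $r_L^{-1}\B$, the differences $g-x_j$ and $F_j-G(g)$ are negligible for $j>J-B$. Summing over $j$, we obtain
\begin{equation}\label{eqn:almosthol}
\operatorname{dist}\big(G(g)-\iota_gu,\ A(\B)^m\big)\ \text{ is negligible},\qquad u=\frac1B\sum_{j=1}^Ju_j .
\end{equation}

In $u_j$, the functions $e_j$ and $e_{j-B}$ have become $\epsilon_j$ and $\epsilon_j+y$, where $y=x_{j+1}\cdot(G_j-G_{j-B})$. The terms of $u_j$ without a factor $\epsilon_j$ add up to $(1+y)G_{j-B}\wedge G_j-y^2G_j\wedge s_{j-B}$. Hence
\begin{equation}\label{eqn:uj}
|u_j-G_{j-B}\wedge G_j|\le K\delta^{-5}M|x_j-x_{j-B}|^2+ClM|\epsilon_j| .
\end{equation}
We sum the terms $G_{j-B}\wedge G_j$ over each residue class modulo $B$, using dyadically the identity
$$G_a\wedge G_b+G_b\wedge G_c=G_a\wedge G_c+(G_b-G_a)\wedge(G_c-G_b).$$
This leaves one term bounded by $4\delta^{-2}$, and one term for each dyadic interval $[a,c]$ of the class. The latter is bounded by $K\delta^{-4}(|x_b-x_a|^2+|x_c-x_b|^2)$, where $b$ is the midpoint. There are at most $K\log L$ generations of such intervals.

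Group all the terms according to the largest index of $G$ that they contain. We get $u=\sum_{j=1}^Jv_j$ with $v_j\in\LL_{i_j}$. For $k$ and $\mu$ as in Lemma \ref{lem:square},
\begin{equation}\label{eqn:carleson}
\sum_{j\ge k}\int|v_j|\,d\mu\le\Lambda:=K\delta^{-5}(M+\log L).
\end{equation}
Indeed, apply that lemma in each residue class and each generation, estimating trivially the boundedly many terms which involve an index at most $k$. The last terms in \eqref{eqn:uj} contribute at most $Cl^2MJ^{1/2}/B\le M$.

By \eqref{eqn:carleson} and the Hahn--Banach theorem, there are $H_k\in\HH_{i_k+1}$ such that
$$\re H_k\ge\Lambda^{-1}\sum_{j\ge k}|v_j|-2\quad\text{on }\bB .$$
Put $U=\sum_kv_ke^{-H_k}$. Since $\sum_kt_k\exp(-\sum_{j\ge k}t_j)\le1$ for nonnegative $t_j$, we have $|U|\le e^2\Lambda$. The functions $e^{-H_k}-1$ belong to $\HH_{i_k+1}$ and are bounded by $e^2+1$. So $U\equiv_0u$ by Lemma \ref{lem:product}.

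The function $G(g)-\iota_gU$ solves \eqref{eqn:bezout} on $\bB$ and is bounded by $K\Lambda$. By \eqref{eqn:almosthol}, it differs negligibly from some $\tilde f\in A(\B)^m$. Then $|g\cdot\tilde f-1|\le1/2$ on $\bB$, and hence on $\B$. The required solution is $\tilde f/(g\cdot\tilde f)$. \qed

\section{End of the proof of Theorem \ref{thm:main}}\label{sect:end}

\subsection{Growth of the solutions}
To prove (i) for $n=3$, transfer the pair \eqref{eqn:data} to $\B$. If $L_k\le\operatorname{artanh}r<L_{k+1}$, then $\log\omega(r)\sim k\log b$. Since $b>2$ is arbitrary, Theorem \ref{thm:lower} gives
$$\liminf_{r\to1}\frac{\log C_g(r)}{\log\omega(r)}\ge\log_2\frac{c_0^2}{2\delta},$$
and $c_0$ is absolute. For $n>3$, regard $g$ as a function of the first three variables, and restrict the solutions to $\B\cap\C^3$.

To prove (ii), iterate Proposition \ref{prop:recursion}. This gives $M(L)\le C(\log L)^\kappa$ for $L\ge e$, with $\kappa=K\log(1/\delta)$. Define $\rho_k$ by $\log\log\frac1{1-\rho_k}=2^k$, and take solutions $f^k$ on $\rho_k\B$ with $|f^k|\le C2^{k\kappa}$. Let $u_k=f^k\wedge f^{k+1}$, so that $\iota_gu_k=f^{k+1}-f^k$. The maps
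$$\tilde f^k(z)=f^k(z)-\iota_{g(z)}\sum_{j<k}u_j(\rho_jz)$$
are solutions on $\rho_k\B$, bounded by $C4^{k\kappa}$. On $\rho_{k-1}\B$ we have
$$|\tilde f^{k+1}(z)-\tilde f^k(z)|\le|u_k(z)-u_k(\rho_kz)|\le C4^{k\kappa}\frac{1-\rho_k}{\rho_k-\rho_{k-1}},$$
which is summable. So $\tilde f^k$ converges to a solution $f$ on $\B$, and $|f|\le C4^{k\kappa}$ on $\rho_{k-1}\B$. That is, $|f(z)|\le C\omega(|z|)^{2\kappa}$. \qed

\subsection{Weighted Hardy and Morrey spaces}

\begin{proof}[Proof of Corollary \ref{cor:weights}]
Take $g$ as in Theorem \ref{thm:main}(i), with $C_g(r)\ge\omega(r)^{\kappa+1}$ for $r$ near $1$. The Poisson--Szeg\H{o} formula gives
$$|f(z)|\lesssim\|f\|_{H^q}(1-|z|)^{-n/q},\qquad|f(z)|\lesssim\|f\|_{HM^{p,s}}(1-|z|)^{-s},$$
with constants independent of $q$ and $s$. Taking $1-r=e^{-q}$ and $1-r=e^{-1/s}$, we obtain (i), with one power of the logarithm to spare.

For (ii), let $f$ be a solution of minimal norm in $H^{pq}$. The function $w=(|f|/\|f\|_{H^{pq}})^{p(q-1)}$ has norm one in $L^{q'}$. Minimality gives $\int|f|^{pq-2}\langle F-f,f\rangle d\sigma=0$ for every solution $F$ in $H^{pq}$. By convexity,
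\begin{equation}\label{eqn:minimal}
\int_\bB|F|^pw\,d\sigma\ge\int_\bB|f|^pw\,d\sigma=\|f\|_{H^{pq}}^p .
\end{equation}
The norm of $M_{HL}$ on $L^{q'}$ is at most $Cq$. Following Rubio de Francia \cite{RuFa}, put $\theta=\sum_{j\ge0}(2Cq)^{-j}M_{HL}^jw$. Then $\theta\ge w$, $\int\theta\,d\sigma\le2$ and $\A_1(\theta)\le2Cq$.

Let $F$ be a solution in $H^p(\theta)$. By \cite[Theorem 1.1]{Ca-Fa-Or}, recalled in the introduction, the maps $F_r+\T_g(1-g\cdot F_r)$ are solutions in $H^{pq}$ which converge to $F$ in $L^p(\theta)$. So $F$ also satisfies \eqref{eqn:minimal}. Taking $q=A/(2C)$ and normalizing $\theta$, we get (ii).

Finally, by (ii) there are weights $\theta_j$ of integral one such that $\|f\|^p_{H^p(\theta_j)}\ge j^3$ for every solution $f$. The weight $1+\sum_jj^{-2}\theta_j$ satisfies (iii).
\end{proof}

\end{document}
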